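# Large-data scattering and asymptotic completeness for the three-dimensional screened Vlasov–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of the repulsive screened Vlasov–Poisson (Vlasov–Yukawa) system on $\mathbb R^3$ with nonnegative $C^1_c$ data decays at the sharp rate and scatters to free transport. The map from initial data to scattering states is a bijection. No smallness or symmetry is assumed. For the unscreened system, the same argument gives algebraic decay of the density in $L^\infty$ for all such data.

## 1. Introduction

For $\kappa\ge0$ and $x,v\in\mathbb R^3$, consider
$$
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla V*\rho,\qquad \rho=\int f\,dv,\qquad V(x)=\frac{e^{-\kappa|x|}}{4\pi|x|}. \tag{1}
$$
We take data in $\mathcal X=\{f\in C^1_c(\mathbb R^6):f\ge0\}$. The case $\kappa>0$ is the screened Vlasov–Poisson system, and $\kappa=0$ is the repulsive Vlasov–Poisson system.

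### Previous results

For $\kappa>0$, the known decay and scattering results are perturbative. Duan [3] proved sharp decay estimates for small data. Iacobelli, Rossi and Widmayer [5] proved small-data scattering in dimensions $d\ge2$. See also [2, 18] for low dimensions. Wang, Xiao and Xiong [14] allow large distributions of two species, under a quasi-neutrality condition that keeps the net charge small. To our knowledge, scattering for general large solutions of (1) was open.

For $\kappa=0$, sharp decay is known for small data [1] and in spherical symmetry [7]. For general data, Illner–Rein [6] and Perthame [9] proved $\|\rho(t)\|_{5/3}\lesssim t^{-3/5}$. Yang [19] bounded the velocity support by $t^{1/8+\varepsilon}$ and the field by $t^{-1/6+\varepsilon}$. Z. Wang improved these bounds [16], and then proved that the velocity support is uniformly bounded [17]. Together with [6, 9], a uniform velocity bound gives $\|\rho(t)\|_\infty\lesssim1$ and $\|E(t)\|_\infty\lesssim t^{-1/3}$.

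### New results

**Theorem 1.** *Let $\kappa>0$ and $f(0)=f_0\in\mathcal X$. The classical solution of (1) is global, and the following hold for $t\ge1$, with $C=C(\kappa,f_0)$.*

*(a) We have $|x-tv|\le C$ on $\operatorname{supp}f(t)$, and*
$$
\|\rho(t)\|_\infty\le Ct^{-3},\qquad \|\nabla\rho(t)\|_\infty+\|E(t)\|_{W^{1,\infty}}\le Ct^{-4}.
$$
*If $f_0\neq0$, the rates for $\rho$ and $E$ are sharp.*

*(b) There is $f_+\in\mathcal X$ such that*
$$
\sup_{y,v}|f(t,y+tv,v)-f_+(y,v)|\le Ct^{-2},\qquad
\sup_\xi\Big|t^3\rho(t,t\xi)-\int f_+(y,\xi)\,dy\Big|\le Ct^{-1}.
$$

*(c) The map $f_0\mapsto f_+$ is a bijection of $\mathcal X$.*

By time reversal the same holds as $t\to-\infty$. The scattering operator $f_-\mapsto f_+$ is therefore a bijection defined on all of $\mathcal X$.

**Theorem 2.** *Let $\kappa=0$ and $f_0\in\mathcal X$. For $t\ge1$,*
$$
\sup_{\operatorname{supp}f(t)}\Big|v-\frac xt\Big|\le Ct^{-1/200},\qquad 
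\|\rho(t)\|_\infty\le Ct^{-3/200},\qquad \|E(t)\|_\infty\le Ct^{-17/50}.
$$
*The velocity of each characteristic in the support converges, uniformly at the rate $t^{-1/200}$.*

Theorem 2 contains the uniform velocity bound of [17], which we do not claim as new. What it adds to that bound is algebraic decay. Its exponents are not optimized, and we do not prove sharp decay or modified scattering for $\kappa=0$.

### Method

We start from an idea of Pankavich [8], who studied the unscreened system in dimensions $d\ge4$. The transported position $x-tv$ controls the field, and the field controls the growth of $x-tv$. Any rate beyond a certain threshold therefore improves itself to the sharp rate. For large data, that initial rate is a hypothesis in [8].

For the screened system, put
$$
Q(t)=\max\{|x-tv|:(x,v)\in\operatorname{supp}f(t)\}.
$$
The feedback loop reads $Q'\lesssim t^{-2}Q^3$, so the threshold is $Q\sim t^{1/2}$. Our main estimate shows that every solution stays below it.

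**Proposition 3.** *Let $\gamma=0$ if $\kappa>0$, and $\gamma=1$ if $\kappa=0$. Let $0\neq f(1)\in\mathcal X$. There is $T_0$ such that, if $T\ge T_0$ and the solution exists on $[1,T_1]$ with $T_1\le T$, then*
$$
Q(t)\le T^{\frac{1+\gamma}2-\frac{1+3\gamma}{800}}\qquad(1\le t\le T_1).
$$

The proof treats slow and fast sources of the field separately. For slow sources, we bound the energy that crosses a fast-moving plane (Lemma 6). This is an energy version of the Pfaffelmoser–Schaeffer observation [10, 12] that a fast particle passes a slow one only once. For fast sources we use Serre's compensated integrability [13], applied to the velocity tails only. Its use to bound the Vlasov density in $L^2_{t,x}$ is due to Z. Wang [15].

### Quoted results

Besides standard inequalities, we use two facts.

**Local theory** (see [11]). Data in $\mathcal X$ launch a unique $C^1$ solution. It is constant along a measure-preserving $C^1$ flow, has compact support locally uniformly in time, and continues as long as its velocity support is bounded. The usual proof needs only $|\nabla V|\lesssim|x|^{-2}$ and $|\nabla^2V|\lesssim|x|^{-3}$, so it covers all $\kappa\ge0$.

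**Serre's inequality** [13, Theorem 2.3]. Let $\Omega\subset\mathbb R^4$ be bounded, open and convex, with outer normal $\mathbf n$. Let $\mathcal A\in C^1(\overline\Omega)$ take values in the symmetric positive semidefinite $4\times4$ matrices. Then
$$
\int_\Omega(\det\mathcal A)^{1/3}\le C\big(\|\mathcal A\mathbf n\|_{L^1(\partial\Omega)}+\|\operatorname{Div}\mathcal A\|_{L^1(\Omega)}\big)^{4/3}, \tag{2}
$$
where $C$ is absolute and $\operatorname{Div}$ is the row-wise divergence.

## 2. The pseudo-conformal frame

Sections 2–5 prove Proposition 3. Implicit constants there depend only on $\kappa$ and $f(1)$. In particular, they do not depend on $T$, $T_1$ or the velocity levels introduced below.

We use the pseudo-conformal variables (compare [4])
$$
\tau=1-\frac1t,\qquad \xi=\frac xt,\qquad p=tv-x,\qquad h(\tau,\xi,p)=f(t,x,v).
$$
The letter $t$ always means $(1-\tau)^{-1}$. Thus $d\tau=t^{-2}dt$ and $0\le\tau\le\tau_1:=1-1/T_1$.

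The map $(x,v)\mapsto(\xi,p)$ preserves volume, and $\sigma:=\int h\,dp=t^3\rho(t,t\xi)$. Characteristics satisfy $d\xi/d\tau=p$ and $dp/d\tau=t^3E$. Hence
$$
\partial_\tau h+p\cdot\nabla_\xi h+F\cdot\nabla_ph=0,\qquad F=-\nabla W*\sigma,\qquad W(\tau,z)=\frac{te^{-\kappa t|z|}}{4\pi|z|}.
$$
With $k(z)=|z|^{-2}$ we have $|\nabla W|\le tk$, and so
$$
|F|\le G:=t\,k*\sigma .
$$

We use the standard interpolation inequality
$$
\Big(\int g\,dp\Big)^{5/3}\lesssim\int|p|^2g\,dp\qquad\text{for }0\le g\le\|f(1)\|_\infty. \tag{3}
$$
Set
$$
H=T^\gamma,\qquad u=T^{3/7}H^{2/7},\qquad \mathcal H=\frac12\iint|p|^2h+\frac12\int\sigma\,(W*\sigma) .
$$

**Lemma 4.** *On $[0,\tau_1]$ we have $\mathcal H\lesssim H$ and $\|\sigma\|_{5/3}\lesssim H^{3/5}$. Moreover,*
$$
\int_0^{\tau_1}\!\!\int\sigma\,\big((\partial_\tau W)_+*\sigma\big)\,d\xi\,d\tau\lesssim H .
$$

*Proof.* The energy identity for a time-dependent even potential gives
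$$
\frac{d\mathcal H}{dt}=\frac12\int\sigma\,(\partial_tW*\sigma)\le\Pi:=\frac12\int\sigma\,\big((\partial_tW)_+*\sigma\big).
$$
Since $\partial_tW=t^{-1}(1-\kappa t|z|)W$, we have $\Pi\le\mathcal H/t$. Therefore $\mathcal H\lesssim t$ and $\Pi\lesssim1$. With (3), this settles the case $\kappa=0$, as in [6, 9].

If $\kappa>0$, then $(\partial_tW)_+\le|z|^{-1}\mathbf 1_{\{|z|<1/(\kappa t)\}}$. This function has $L^{5/4}$ norm $O(t^{-7/5})$. Young's inequality, (3) and $\mathcal H\lesssim t$ give
$$
\Pi\lesssim t^{-7/5}\|\sigma\|_{5/3}^2\lesssim t^{-7/5}\mathcal H^{6/5}\lesssim t^{-6/5}\mathcal H .
$$
By Gronwall's inequality, $\mathcal H\lesssim1$ and $\int\Pi\,dt\lesssim1$. ∎

**Lemma 5.** *We have $\|W*\sigma\|_\infty\lesssim u^2$. There is also a function $\beta\ge0$, independent of $(\tau,\xi)$, such that*
$$
\int_{|z|\ge r}\frac{|\nabla W(z)|^2}{W(z)}\,\sigma(\xi-z)\,dz\le\beta(r)^2\quad(r>0),\qquad \int_0^\infty\beta(r)\,dr\lesssim u .
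$$

*Proof.* Put $\widetilde W=(1+\kappa t|z|)^2W$. Then
$$
\frac{|\nabla W|^2}{W}=\frac{\widetilde W}{|z|^2},\qquad W\le\widetilde W\lesssim \frac{t}{|z|}e^{-\kappa t|z|/2}.
$$
If a set of diameter $R$ carries mass $M$, then $M^2te^{-\kappa tR}/(4\pi R)\le2\mathcal H$. By covering, a ball of radius $2R$ carries mass $\lesssim(HR/t)^{1/2}e^{\kappa tR/2}$. By Hölder's inequality, its mass is also $\lesssim H^{3/5}R^{6/5}$. Therefore
$$
\int_{R\le|z|<2R}\widetilde W(z)\,\sigma(\xi-z)\,dz\lesssim\min\{(TH/R)^{1/2},\,TH^{3/5}R^{1/5}\}=u^2\theta(R/r_0),
$$
where $r_0=T^{-5/7}H^{-1/7}$ and $\theta(s)=\min\{s^{-1/2},s^{1/5}\}$. Summing over dyadic annuli proves both claims, with $\beta(r)=Cur^{-1}\theta(r/r_0)^{1/2}$. ∎

## 3. Energy crossing a fast plane

For $\nu>0$ define
$$
\sigma_\nu=\int_{|p|>\nu}h\,dp,\qquad D_\nu(\tau)=\int\sigma_\nu G\,d\xi .
$$
Fix a smooth function $\chi$ with $0\le\chi\le1$, equal to $1$ for $|p|\le1$ and to $0$ for $|p|\ge2$. We write $d\xi'$ for area measure on a plane.

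**Lemma 6.** *There is a constant $C_0\ge1$ with the following property. Let $\nu\ge C_0u$, let $I\subset[0,\tau_1]$ be a closed interval, and let $\omega$ be a unit vector. Suppose that $Z\in C^1(I)$ satisfies $Z'\ge3\nu$. Then, for every $b\in\mathbb R$,*
$$
\int_I\int_{\omega\cdot\xi=Z(\tau)+b}\int_{|p|\le\nu}|p|^2h\,dp\,d\xi'\,d\tau\lesssim\frac H\nu+\int_ID_\nu\,d\tau .
$$

*Proof.* Let $h^\flat=\chi(p/\nu)h$, and define
$$
\sigma^\flat=\int h^\flat dp,\qquad j=\int p\,h^\flat dp,\qquad\phi=W*\sigma^\flat,\qquad\mathcal E=\frac12\int(|p|^2+\phi)h^\flat dp .
$$
Then $0\le\sigma-\sigma^\flat\le\sigma_\nu$, and
$$
(\partial_\tau+p\cdot\nabla_\xi+F\cdot\nabla_p)h^\flat=s,\qquad |s|\lesssim\nu^{-1}Gh\,\mathbf 1_{\{\nu<|p|<2\nu\}}.
$$
The function
$$
\Phi(b)=\int_I\int_{\omega\cdot\xi=Z(\tau)+b}\mathcal E\,d\xi'\,d\tau
$$
is continuous and compactly supported. It suffices to bound its maximum.

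Let $\Psi$ be smooth and nondecreasing from $0$ to $1$, with $\Psi'$ compactly supported. Put $\psi(\tau,\xi)=\Psi(\omega\cdot\xi-Z(\tau))$. Use the equation for $h^\flat$, the identity $\partial_\tau\sigma^\flat+\operatorname{div}j=\int s\,dp$, and the evenness of $W$. This gives
$$
\frac d{d\tau}\int\psi\,\mathcal E=\frac12\iint(\partial_\tau\psi+p\cdot\nabla\psi)(|p|^2+\phi)h^\flat+R_1+R_2+R_3, \tag{4}
$$
where
$$
\begin{aligned}
R_1&=\frac12\iint\big(\psi(\eta)-\psi(\xi)\big)\,j(\xi)\cdot\nabla W(\xi-\eta)\,\sigma^\flat(\eta)\,d\eta\,d\xi,\\
R_2&=\frac12\int\psi\,\sigma^\flat\,(\partial_\tau W*\sigma^\flat),\\
R_3&=-\int\psi\,j\cdot\big(\nabla W*(\sigma-\sigma^\flat)\big)+\frac12\iint\big[\psi|p|^2+\psi\phi+W*(\psi\sigma^\flat)\big]s .
\end{aligned}
$$

On the support of $h^\flat$ we have $|p|\le2\nu$, so $\partial_\tau\psi+p\cdot\nabla\psi\le-\nu\Psi'$. The integral over $I$ of the first term on the right of (4) is thus at most $-\nu\int\Psi'\Phi\,db$.

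Lemma 4 gives $0\le\int\psi\mathcal E\le CH$ and $\int_IR_2\le CH$.

For $R_3$, we have $|j|\le2\nu\sigma$ and $t\int\sigma\,(k*\sigma_\nu)=D_\nu$. By Lemma 5, the bracket is $O(\nu^2)$ on the support of $s$. Hence $|R_3|\lesssim\nu D_\nu$.

For $R_1$, write $a=\omega\cdot\xi-Z(\tau)$. Then
$$
|\psi(\eta)-\psi(\xi)|\le\int\Psi'(b)\,\mathbf 1_{\{|\xi-\eta|\ge|a-b|\}}\,db .
$$
The Cauchy–Schwarz inequality and Lemma 5 give
$$
\int_{|\xi-\eta|\ge r}|\nabla W(\xi-\eta)|\,\sigma^\flat(\eta)\,d\eta\le\phi(\xi)^{1/2}\beta(r).
$$
Since $|j|\phi^{1/2}\le\mathcal E$, it follows that
$$
\int_I|R_1|\,d\tau\le\iint\Psi'(b)\,\beta(|a-b|)\,\Phi(a)\,da\,db\lesssim u\max\Phi .
$$

Integrating (4) over $I$ now yields
$$
\nu\int\Psi'\Phi\,db\le C\Big(H+\nu\int_ID_\nu+u\max\Phi\Big).
$$
Let $\Psi'$ concentrate at a maximum point of $\Phi$. If $C_0\ge2C$, the last term can be absorbed into the left side. ∎

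Define the force majorant generated by particles of speed at most $\mu$, and the logarithmic length of a set of times:
$$
G_\mu=t\,k*(\sigma-\sigma_\mu),\qquad \ell(I)=\int_It\,d\tau\le\log T .
$$

**Lemma 7.** *Let $\nu\ge C_0u$ and $0<\mu\le\nu$. Let $(X,P)$ be a characteristic such that $\omega\cdot P\ge3\nu$ on a closed interval $I$, for some unit vector $\omega$. Then*
$$
\int_IG_\mu(\tau,X(\tau))\,d\tau\lesssim\big(\mu T\,\ell(I)\,\Gamma\big)^{1/2},\qquad\text{where }\ \Gamma=\frac H\nu+\int_ID_\nu\,d\tau .
$$

*Proof.* Put
$$
w(\tau,b)=\int_{\omega\cdot(\xi-X(\tau))=b}(\sigma-\sigma_\mu)^{5/3}\,d\xi'.
$$
By (3) and Lemma 6 with $Z=\omega\cdot X$, we have $\int_Iw(\tau,b)\,d\tau\lesssim\Gamma$ for every $b$.

Fix $r>0$. In the ball $|\xi-X|\le r$, use $\sigma-\sigma_\mu\lesssim\mu^3$. Outside it, apply Hölder's inequality on each plane. The $L^{5/2}$ norm of $|\xi-X|^{-2}\mathbf 1_{\{|\xi-X|>r\}}$ on the plane at offset $b$ is $\lesssim(r+|b|)^{-6/5}$. Thus
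$$
G_\mu(\tau,X)\lesssim t\mu^3r+t\int_{\mathbb R}(r+|b|)^{-6/5}w(\tau,b)^{3/5}\,db .
$$
Integrate in $\tau$, using Hölder's inequality and $\int_It^{5/2}d\tau\le T^{3/2}\ell(I)$. We obtain
$$
\int_IG_\mu(\tau,X)\,d\tau\lesssim r\mu^3\ell(I)+r^{-1/5}(T\Gamma)^{3/5}\ell(I)^{2/5}.
$$
Optimizing in $r$ proves the lemma. ∎

## 4. Velocity tails

Define the nonincreasing functions
$$
m(\nu)=\sup_\tau\int\sigma_\nu\,d\xi,\qquad J(\nu)=\int_0^{\tau_1}D_\nu\,d\tau,\qquad S(\nu)=\int_0^{\tau_1}\!\!\int\sigma_\nu^2\,d\xi\,d\tau .
$$
The quantity $J(\nu)$ bounds the total impulse that particles receive while their speed exceeds $\nu$.

**Lemma 8.** *For $\nu\ge Q(1)$,*
$$
m(\nu)\lesssim H\nu^{-2},\qquad m(2\nu)\lesssim\nu^{-1}J(\nu),\qquad S(2\nu)\lesssim\nu^{-1/3}J(\nu)^{4/3}.
$$

*Proof.* The first bound follows from Lemma 4.

Let $h^\sharp=(1-\chi(p/\nu))h$, which vanishes at $\tau=0$. Put $\sigma^\sharp=\int h^\sharp dp\ge\sigma_{2\nu}$ and $q=(\nu,p)\in\mathbb R^4$. If $a(p)$ is either $|q|$ or a component of $q$, then
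$$
\Big|\partial_\tau\int a\,h^\sharp dp+\operatorname{div}_\xi\int p\,a\,h^\sharp dp\Big|
=\Big|\int h\,F\cdot\nabla_p\big[(1-\chi(p/\nu))a\big]dp\Big|\lesssim G\sigma_\nu. \tag{5}
$$
Taking $a=|q|$ gives $\iint|q|h^\sharp\lesssim J(\nu)$ at all times. This proves the second bound.

Now regard $\mathcal A=\int q\otimes q\,h^\sharp dp$ as a function of $(\nu\tau,\xi)\in\Omega=(0,\nu\tau_1)\times B_R$. Choose $R$ so large that $\mathcal A$ vanishes on the lateral boundary. By (5) and the bound just proved,
$$
\|\operatorname{Div}\mathcal A\|_{L^1(\Omega)}+\|\mathcal A\mathbf n\|_{L^1(\partial\Omega)}\lesssim\nu J(\nu).
$$

Where $\sigma^\sharp>0$, let $\bar p$ be the mean velocity of $h^\sharp$, and let $\Sigma=\int(p-\bar p)\otimes(p-\bar p)\,h^\sharp dp$. Then $\det\mathcal A=\nu^2\sigma^\sharp\det\Sigma$. Apply (3) after the volume-preserving change of variables
$$
p\mapsto(\det\Sigma)^{1/6}\Sigma^{-1/2}(p-\bar p).
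$$
This gives $(\det\Sigma)^{1/3}\gtrsim(\sigma^\sharp)^{5/3}$, and hence $(\det\mathcal A)^{1/3}\gtrsim\nu^{2/3}\sigma_{2\nu}^2$. Inequality (2) now yields $\nu^{5/3}S(2\nu)\lesssim(\nu J(\nu))^{4/3}$. ∎

**Lemma 9.** *For $\nu\ge\max\{Q(1),C_0u\}$ and $0<\mu\le\nu$,*
$$
J(4\nu)\lesssim\nu^{-1}\big(\mu TH\,m(\nu)J(\nu)\log T\big)^{1/2}+T^{2/3}m(\nu)^{2/3}S(\nu)^{1/6}S(\mu)^{1/2}.
$$

*Proof.* In the definition of $J(4\nu)$, split $G=G_\mu+t\,k*\sigma_\mu$.

*Fast sources.* The Hardy–Littlewood–Sobolev inequality and interpolation give
$$
\int\sigma_{4\nu}\,(k*\sigma_\mu)\lesssim\|\sigma_\nu\|_{6/5}\|\sigma_\mu\|_2\le m(\nu)^{2/3}\|\sigma_\nu\|_2^{1/3}\|\sigma_\mu\|_2 .
$$
Multiply by $t$ and apply Hölder's inequality in $\tau$ with exponents $3,6,2$. Since $\int t^3d\tau\le T^2$, this gives the second term of the claim.

*Slow sources.* Fix a characteristic $(X,P)$ in the support of $h$, and let $U=\{\tau:|P(\tau)|>\nu\}$. We cover $\{|P|\ge4\nu\}$ by closed intervals $I_1,\dots,I_n$ with disjoint interiors, as follows. Start each interval at the first remaining time at which $|P|\ge4\nu$. End it when $\int_{I_i}G(\tau,X)\,d\tau$ reaches $\nu$, or at $\tau_1$ if that comes first. The process stops because $G$ is bounded.

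Let $\omega_i$ be the direction of $P$ at the start of $I_i$. Since $|P'|\le G(\tau,X)$, we have $\omega_i\cdot P\ge3\nu$ on $I_i$. In particular $I_i\subset U$.

Every interval except possibly the last carries impulse $\nu$. Also $|P(0)|\le\nu$, so before $I_1$ the particle receives impulse at least $3\nu$ at times in $U$. Therefore
$$
n\nu\le\int_UG(\tau,X)\,d\tau .
$$
Apply Lemma 7 on each $I_i$ and sum using the Cauchy–Schwarz inequality:
$$
\int_{\{|P|>4\nu\}}G_\mu(\tau,X)\,d\tau\lesssim\big(\mu T\ell(U)\big)^{1/2}\Big(\int_U\big[H\nu^{-2}G(\tau,X)+D_\nu(\tau)\big]d\tau\Big)^{1/2}. \tag{6}
$$

Let $\langle\cdot\rangle$ denote integration over characteristics with respect to $h(0)\,d\xi\,dp$. Since the flow preserves measure, the left side of (6) integrates to $\iint\sigma_{4\nu}G_\mu\,d\xi\,d\tau$. For the same reason,
$$
\langle\ell(U)\rangle\le m(\nu)\log T,\qquad\Big\langle\int_UG(\tau,X)\,d\tau\Big\rangle=J(\nu),
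$$
$$
\Big\langle\int_UD_\nu\,d\tau\Big\rangle\le m(\nu)J(\nu)\lesssim H\nu^{-2}J(\nu).
$$
A further application of the Cauchy–Schwarz inequality gives the first term of the claim. ∎

## 5. Proof of Proposition 3

Set
$$
\Lambda=(TH)^{1/2},\qquad N=TH^3,\qquad L=N^{1/800}.
$$
We must show that $|p|\le\Lambda/L$ on the support of $h$ when $T$ is large. Note that $\log T\lesssim\log L$.

Normalize the tail quantities by
$$
\mathsf m(a)=T\,m(\Lambda a),\qquad\mathsf J(a)=\Lambda H^{-1}J(\Lambda a),\qquad\mathsf S(a)=\Lambda^{5/3}H^{-4/3}S(\Lambda a).
$$
We have $\Lambda=N^{1/14}u$ and $u\ge1$. For large $T$, every $a\ge L^{-14}$ therefore satisfies $\Lambda a\ge\max\{Q(1),C_0u\}$. For such $a$, Lemma 8 becomes
$$
\mathsf m(2a)\lesssim\min\{a^{-2},\,a^{-1}\mathsf J(a)\},\qquad\mathsf S(2a)\lesssim a^{-1/3}\mathsf J(a)^{4/3}. \tag{7}
$$
For $0<b\le2a$, Lemma 9 with $\nu=2\Lambda a$ and $\mu=\Lambda b$ gives
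$$
\mathsf J(8a)\lesssim a^{-1}\big(b\,\mathsf m(2a)\,\mathsf J(a)\log T\big)^{1/2}+N^{-1/18}\,\mathsf m(2a)^{2/3}\,\mathsf S(2a)^{1/6}\,\mathsf S(b)^{1/2}. \tag{8}
$$
The small factor $N^{-1/18}=(\Lambda H)^{-1/9}$ is the source of the gain.

**An iteration principle.** The Hardy–Littlewood–Sobolev inequality, conservation of mass and Lemma 4 give
$$
J(\nu)\lesssim\log T\,\sup_\tau\|\sigma\|_{3/2}^2\lesssim H^{6/5}\log T .
$$
Hence $\mathsf J\lesssim N=L^{800}$ at every level. Fix $n_0=10^4$, and suppose that
$$
\mathsf J(8a)\lesssim L^{-1/8}\mathsf J(a)+M\qquad\text{for }8^{-n_0}a_0\le a\le a_0. \tag{9}
$$
Iterating $n_0$ times gives
$$
\mathsf J(a_0)\lesssim L^{-450}+M. \tag{10}
$$
Because $n_0$ is fixed, the constants do not depend on $T$. To verify (9) we use the elementary inequalities
$$
c^{1/9}y^{8/9}\le L^{-1/8}y+Lc,\qquad(cy\log T)^{1/2}\lesssim L^{-1/8}y+Lc\qquad(c,y\ge0). \tag{11}
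$$

**Step 1: a rough bound at level $L^{-13}$.** Let $8^{-n_0}L^{-13}\le a\le L^{-13}$, and take $b=2a$ in (8). Using $\mathsf m(2a)\lesssim a^{-2}$ and the bound on $\mathsf S$ in (7), we get
$$
\mathsf J(8a)\lesssim\big(a^{-3}\mathsf J(a)\log T\big)^{1/2}+\big(N^{-1/2}a^{-14}\big)^{1/9}\mathsf J(a)^{8/9}.
$$
Here $a^{-3}\lesssim L^{39}$ and $N^{-1/2}a^{-14}\lesssim L^{-218}$. By (11), condition (9) holds with $M=L^{40}$. Then (10) and (7) give
$$
\mathsf J(L^{-13})\lesssim L^{40},\qquad\mathsf S(2L^{-13})\lesssim L^{173/3}\le L^{58}.
$$

**Step 2: smallness at level $L^{-4}$.** Let $8^{-n_0}L^{-4}\le a\le L^{-4}$, and take $b=2L^{-13}$ in (8). This time we use $\mathsf m(2a)\lesssim a^{-1}\mathsf J(a)$, which gives
$$
\mathsf J(8a)\lesssim(ba^{-3}\log T)^{1/2}\,\mathsf J(a)+\big(N^{-1/2}a^{-13/2}\mathsf S(b)^{9/2}\big)^{1/9}\mathsf J(a)^{8/9}.
$$
Now $ba^{-3}\lesssim L^{-1}$, and by Step 1,
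$$
N^{-1/2}a^{-13/2}\mathsf S(b)^{9/2}\lesssim L^{-400+26+261}=L^{-113}.
$$
So (9) holds with $M=L^{-112}$. Consequently,
$$
\mathsf J(L^{-4})\lesssim L^{-112},\qquad\mathsf S(2L^{-4})\lesssim L^{-148}. \tag{12}
$$

**Step 3: no particle reaches level $L^{-1}$.** Let $Q_*$ be the maximum of $|p|$ on the support of $h$ over $[0,\tau_1]$. Suppose that $Q_*\ge\Lambda/L$. Put $\nu=Q_*/4$ and $\mu=2\Lambda L^{-4}$. For large $T$ we have $\nu\ge\max\{\mu,Q(1),C_0u\}$.

Choose a characteristic in the support and a time $\tau_*$ with $|P(\tau_*)|=Q_*$. Since $|P(0)|\le\nu$, there is an interval $I$ ending at $\tau_*$ such that
$$
\int_IG(\tau,X)\,d\tau=\nu .
$$
On $I$ we have $\omega\cdot P\ge3\nu$, where $\omega=P(\tau_*)/Q_*$.

By (12), $H/\nu+J(\nu)\lesssim LH/\Lambda$. Lemma 7 therefore gives
$$
\int_IG_\mu(\tau,X)\,d\tau\lesssim\Lambda L^{-3/2}(\log T)^{1/2}\le Q_*L^{-1/2}(\log T)^{1/2}.
$$

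For the remaining part of $G$, we have
$$
\|k*\sigma_\mu\|_\infty\lesssim\|\sigma_\mu\|_\infty^{1/3}\|\sigma_\mu\|_2^{2/3}\lesssim Q_*\|\sigma_\mu\|_2^{2/3}.
$$
Since $\int t^{3/2}d\tau\le2T^{1/2}$, Hölder's inequality and (12) yield
$$
\int_It\,\|k*\sigma_\mu\|_\infty\,d\tau\lesssim Q_*\big(TS(\mu)\big)^{1/3}=Q_*\big(N^{1/6}\mathsf S(2L^{-4})\big)^{1/3}\lesssim Q_*L^{-4}.
$$

Adding the two parts gives
$$
\frac{Q_*}4\lesssim Q_*\big(L^{-1/2}(\log T)^{1/2}+L^{-4}\big).
$$
This is impossible for large $T$. Hence $Q_*<\Lambda/L$, which proves Proposition 3. ∎

## 6. Proofs of the theorems

We may assume $f_0\ne0$. Along characteristics,
$$
\frac d{dt}\frac xt=\frac p{t^2},\qquad v=\frac xt+\frac pt. \tag{13}
$$
Proposition 3 therefore bounds the velocity support on bounded time intervals. By time translation and the symmetry $f(t,x,v)\mapsto f(-t,x,-v)$, all solutions with data in $\mathcal X$ exist for all $t\in\mathbb R$. Taking $T_1=T$ in Proposition 3, we obtain for $t\ge1$
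$$
Q(t)\lesssim t^{1/2-1/800}\quad(\kappa>0),\qquad Q(t)\lesssim t^{1-1/200}\quad(\kappa=0). \tag{14}
$$

### Proof of Theorem 2

The first bound is (14). The second follows from $\|\rho\|_\infty\lesssim(Q/t)^3$. Lemma 4 gives $\|\rho\|_{5/3}=t^{-6/5}\|\sigma\|_{5/3}\lesssim t^{-3/5}$, so
$$
\|E\|_\infty\lesssim\|\rho\|_{5/3}^{5/9}\|\rho\|_\infty^{4/9}\lesssim t^{-1/3-1/150}=t^{-17/50}.
$$
By (13) and (14), $x/t$ and $v$ converge along each characteristic to a common limit, at the uniform rate $t^{-1/200}$. ∎

### Proof of Theorem 1

Let $\kappa>0$, so that $V$ and $\nabla V$ are integrable. Following [8], set $g(t,y,v)=f(t,y+tv,v)$. Then
$$
\partial_tg+B\cdot\nabla_{y,v}g=0,\qquad B(t,y,v)=\big(-tE(t,y+tv),\,E(t,y+tv)\big),
$$
and
$$
\rho(t,x)=t^{-3}\int g\Big(t,y,\frac{x-y}t\Big)dy. \tag{15}
$$
In particular,
$$
\|\rho\|_\infty\lesssim t^{-3}Q^3,\qquad\|\nabla\rho\|_\infty\lesssim t^{-4}Q^3\|\nabla_vg\|_\infty. \tag{16}
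$$

**The support.** We have $\|E\|_\infty\le\|\nabla V\|_1\|\rho\|_\infty$, and $\dot y=-tE$ along characteristics. By (16) and (14),
$$
Q(t)\le Q(1)+C\int_1^ts^{-2}Q(s)^3\,ds\le Q(1)+C\int_1^ts^{-1-1/400}Q(s)\,ds .
$$
Gronwall's inequality gives $Q\lesssim1$, and so $\|\rho\|_\infty\lesssim t^{-3}$.

**Derivatives.** Along characteristics,
$$
\frac d{dt}\partial_{y_i}g=\partial_iE\cdot(t\nabla_yg-\nabla_vg),\qquad\frac d{dt}\partial_{v_i}g=t\,\partial_iE\cdot(t\nabla_yg-\nabla_vg). \tag{17}
$$
Let $A(t)=3+\|\nabla_yg\|_\infty+t^{-1}\|\nabla_vg\|_\infty$. Integrating (17) gives
$$
A(t)\lesssim1+\int_1^ts\|\nabla E\|_\infty A\,ds,\qquad\|\nabla_vg(t)\|_\infty\lesssim1+\int_1^ts^2\|\nabla E\|_\infty A\,ds. \tag{18}
$$

Split the convolution $\nabla V*\partial_i\rho$ at radius $r\le1$, and integrate by parts in the outer region. This gives
$$
\|\nabla E\|_\infty\lesssim r\|\nabla\rho\|_\infty+(1+\log(1/r))\|\rho\|_\infty. \tag{19}
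$$
With $r=1/A$, we find $\|\nabla E\|_\infty\lesssim t^{-3}\log A$. Hence $A(t)\lesssim1+\int_1^ts^{-2}A\log A\,ds$, and the logarithmic Gronwall inequality shows that $A$ is bounded.

Next, $\|\nabla E\|_\infty\lesssim\|\nabla\rho\|_\infty\lesssim t^{-4}\|\nabla_vg\|_\infty$. The second inequality in (18) and Gronwall's inequality then bound $\|\nabla_vg\|_\infty$. Since $E=-V*\nabla\rho$, the upper bounds in (a) follow from (16).

**Sharpness.** By (13), $\rho(t)$ is supported in a ball $|x|\le Rt$ with $R$ fixed. Conservation of mass gives $\|\rho\|_\infty\gtrsim t^{-3}$. It also shows that the average of $V*\rho$ over $|x|\le2Rt$ is $\gtrsim t^{-3}$. On the sphere $|x|=2Rt$, the potential $V*\rho$ is exponentially small in $t$. Therefore $\|E\|_\infty\gtrsim t^{-4}$ for large $t$. This completes (a).

**Scattering.** Part (a) gives
$$
\|B(t)\|_\infty\lesssim t^{-3},\qquad\|\nabla_{y,v}B(t)\|_\infty\lesssim t^{-2}. \tag{20}
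$$
Both bounds are integrable in time. The flow of $B$ from time $1$ to time $t$, and its inverse, therefore converge in $C^1$ as $t\to\infty$. The limit $\Theta$ is a $C^1$ diffeomorphism at bounded distance from the identity.

Put $f_+=g(1)\circ\Theta^{-1}\in\mathcal X$. Since $\|\partial_tg\|_\infty\lesssim t^{-3}$, we have $\|g(t)-f_+\|_\infty\lesssim t^{-2}$. Inserting this in (15), and using the bounds on $Q$ and $\nabla_vg$, gives the asymptotics of $\rho$. This proves (b).

**Injectivity.** Let $g$ and $\tilde g$ be solutions on a subinterval of $[1,\infty)$ whose $y$-supports and gradients are bounded by $K$. By (15),
$$
\|B-\tilde B\|_\infty\le C_Kt^{-2}\|g-\tilde g\|_\infty .
$$
Gronwall's inequality, in either time direction, gives
$$
\|g(t)-\tilde g(t)\|_\infty\le C_K\|g(s)-\tilde g(s)\|_\infty \tag{21}
$$
for all $s,t$ in the interval. If two global solutions have the same scattering state, letting $s\to\infty$ shows that they coincide.

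**Surjectivity.** Given $f_+\in\mathcal X$, let $g_n$ be the global solution with $g_n(n)=f_+$. Let $Q_n(t)$ be the radius of its $y$-support, and put
$$
K_n(t)=1+Q_n(t)+\|\nabla_{y,v}g_n(t)\|_\infty .
$$
The value $K_*=K_n(n)$ does not depend on $n$. By (16) and (17),
$$
K_n(t)\le K_*+C\int_t^ns^{-2}K_n(s)^5\,ds\qquad(1\le t\le n),
$$
where $C$ depends only on $\kappa$ and $\|f_+\|_\infty$. Hence there is $t_0$, independent of $n$, such that $K_n\le2K_*$ on $[t_0,n]$. The bounds (20) then hold on $[t_0,n]$, uniformly in $n$.

For $n'>n\ge t_0$, it follows that $\|g_{n'}(n)-f_+\|_\infty\lesssim n^{-2}$. By (21),
$$
\sup_{t_0\le t\le n}\|g_{n'}(t)-g_n(t)\|_\infty\lesssim n^{-2}.
$$
So $g_n$ converges uniformly on bounded subintervals of $[t_0,\infty)$ to a function $g$ satisfying $\|g(t)-f_+\|_\infty\lesssim t^{-2}$.

On these intervals the densities converge uniformly and have uniformly bounded gradients. Applying (19) to differences shows that the fields converge uniformly together with their spatial gradients. The limiting vector field $B$ therefore satisfies (20) and has a $C^1$ flow, along which $g$ is constant.

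Consequently $g(t)$ is the composition of $f_+$ with the $C^1$ flow of $B$ from $t$ to $\infty$. It thus defines a classical solution of (1) on $[t_0,\infty)$ with values in $\mathcal X$. Continuing this solution back to $t=0$ gives $f_0\in\mathcal X$ with scattering state $f_+$. This proves (c). ∎
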